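\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\En}{{\mathcal E}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section} \numberwithin{theorem}{section}

\begin{document}

\title[Slowly decaying Jacobi matrices]
{A Killip--Simon theorem for slowly decaying Jacobi matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Killip--Simon theorem beyond the Hilbert--Schmidt class.
For each $0<s\le1$, we give a necessary and sufficient condition on the
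spectral measure of a bounded Jacobi matrix for
$\sum n^{-s}(b_n^2+a_n^2-1-\log a_n^2)$ to be finite. Such a matrix may
have no absolutely continuous spectrum, and may have essential spectrum
outside $[-2,2]$. The Szeg\H{o} integral and the Lieb--Thirring sum are
replaced by Green's functions and equilibrium measures of the sets where
the spectral measure is not too small.
\end{abstract}

\maketitle

\section{Introduction}
We first fix notation. Throughout, $J$ is a bounded Jacobi matrix on
$l^2(\N)$, with diagonal entries $b_n\in\R$ and off-diagonal entries
$a_n>0$, and $\nu$ is its spectral measure for the vector $\delta_1$. We
measure the distance from the free matrix by
$$\tau_n:=\tfrac14 b_n^2+\tfrac12(a_n^2-1-\log a_n^2),\qquad
S_n:=\sum_{k=1}^n\tau_k .$$
One always has $\tau_n\ge\frac14b_n^2+\frac12(a_n-1)^2$, and the two
sides are comparable if $\inf a_n>0$. The semicircle law on $[-2,2]$ is
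$d\sigma=\frac1{2\pi}\sqrt{4-x^2}\,dx$.

For an integer $m\ge1$, an \emph{$m$-cell} is an interval
$\Delta=[i2^{-m},(i+1)2^{-m}]$ with $i\in\mathbb Z$. We call it
\emph{heavy} if $\nu(\Delta)\ge|\Delta|^2$, and we set
$$E_m:=\text{the union of the heavy $m$-cells}.$$
Let $g_m$ be the Green's function, with pole at infinity, of the
complement of $E_m\cap[-2,2]$. If this set contains no interval, we put
$g_m\equiv\infty$. Let $\omega_m$ be the equilibrium measure of
$E_m\cup[-2,2]$.

We will prove:

\begin{theorem}\label{main}
Let $J$ be a bounded Jacobi matrix and let $0<s\le1$. Then these two
conditions are equivalent:
\begin{enumerate}
\item $\displaystyle\sum_{n=1}^\infty n^{-s}\tau_n<\infty$.
\item For some $m_0$,
$$\sum_{m=m_0}^\infty m^{-s}\Bigl(\int_{-2}^2 g_m(x)^s\,d\sigma(x)
+\int_{|x|>2}(|x|-2)^{1+s/2}\,d\omega_m(x)\Bigr)<\infty .$$
\end{enumerate}
\end{theorem}

For $s=0$, Killip and Simon \cite{KS} showed that (1) holds if and only
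if the essential spectrum is $[-2,2]$, $\int\log\nu'\,d\sigma>-\infty$,
and the eigenvalues off $[-2,2]$ obey $\sum(|E|-2)^{3/2}<\infty$.
Ryckman \cite{Ryckman} characterized a smaller class, in which the tails
of $\sum b_k$ and $\sum(a_k^2-1)$ are square summable against the weight
$n$. These theorems are phrased in terms of the density $\nu'$ and the
isolated eigenvalues. That is not possible for any $s>0$. Condition (1)
then admits decaying potentials with dense pure point spectrum
\cite{Simon82,KLS}, as well as sparse potentials that create new
essential spectrum. For $s>1$, condition (1) holds whenever
$\inf a_n>0$. So for such matrices Theorem \ref{main} covers every
negative power weight that imposes a restriction.

Theorem \ref{main} rests on an estimate for $S_n$ which is valid for all
bounded Jacobi matrices. Fix an integer $R\ge\max(4,\|J\|)$. For a
compact interval $X$ let
$$\kappa_m(X):=\Bigl(\log\frac{e|X|}{\capa(E_m\cap X)}\Bigr)^{-1}\in[0,1),$$
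where $\capa$ is logarithmic capacity. We call $X$ \emph{$m$-thin} if
$\kappa_m(X)<\kappa_*$. Here $\kappa_*$ is any sufficiently small
positive constant; how small depends only on $R$.

For $j\ge0$, divide $[0,\pi]$ into $2^j$ equal closed intervals, and let
$\X_j$ be the family of their images under $x=2\cos\theta$. Let
$T_{j,m}$ be the union of the $m$-thin members of $\X_j$. Outside
$[-2,2]$ we use the intervals $Z_0=[3,R+1]$ and
$Z_j=[2+4^{-j},2+4^{1-j}]$, $j\ge1$. Define
\begin{gather*}
\phi_{j,m}:=\sigma(T_{j,m})+8^{-j}\bigl(\kappa_m(Z_j)+\kappa_m(-Z_j)\bigr),\\
\Phi_n:=\sum_{1\le 2^j\le n}2^{-j}n\;\phi_{j,\lfloor2^{-j}n\rfloor}.
\end{gather*}

\begin{theorem}\label{twosided}
There are $A\in\N$ and $C>0$, depending only on $R$ and $\kappa_*$, such
that for all $n\ge2$,
$$\min(S_n,n)\le C(\Phi_{An}+\log n)\qquad\text{and}\qquad
\Phi_n\le C(S_{An}+\log n).$$
\end{theorem}

In particular, for $0<\gamma<1$ we have $S_n=O(n^\gamma)$ if and only if
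$\Phi_n=O(n^\gamma)$. The same holds for the rates $o(n)$ and
$O(\log n)$.\footnote{Sets like $E_m$ come from criterion $\Lambda^*$ of
Stahl and Totik \cite[Chapter 4]{ST}, which implies regularity of $\nu$.
Simon \cite{SimonCN} showed that regularity on $[-2,2]$ implies Ces\`aro
convergence of the parameters. On the circle, the question of rates
outside the Szeg\H{o} class was studied by Borichev, Kononova and Sodin
\cite{BKS1,BKS2}; see also \cite{Gubkin}. They obtain two-sided bounds
for several classes of measures, and a capacity criterion for
superexponential decay of the monic norms.} Because of the error
$\log n$, the theorem does not distinguish rates slower than this, and it
does not reprove the case $s=0$.

Here is a consequence whose statement involves no potential theory.

\begin{corollary}\label{bilip}
Let $\Theta$ be an increasing bi-Lipschitz map of $\R$ that fixes $\pm2$.
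Suppose the spectral measure of $\widetilde J$ obeys
$C^{-1}\Theta_*\nu\le\tilde\nu\le C\Theta_*\nu$ for some $C$. Then for
$0<s\le1$, condition (1) holds for $\widetilde J$ if and only if it holds
for $J$.
\end{corollary}

The proof is organized as follows. Let $p_n$ be the orthonormal
polynomials of $\nu$, and let $x_1<\dots<x_n$ be the zeros of $p_n$. Put
$F(x)=\frac12\int_2^{|x|}\sqrt{t^2-4}\,dt$ for $|x|>2$, and $F=0$ on
$[-2,2]$. We start from a finite sum rule.\footnote{This is a truncated
form of the $P_2$ sum rule of \cite{KS}. The link between $F$ and the
potential of the semicircle law is familiar from \cite{GNR}, and the trace
computation appears in \cite{SimonCN}.}

\begin{proposition}\label{sumrule}
Let $F_n=\sum_iF(x_i)$, and let
$$Q_n=\int\log_+|p_n(x)|\,d\sigma(x),\qquad
\widetilde Q_n=\int\log_+|p_n(x+in^{-2})|\,d\sigma(x).$$
For $n\ge2$, both $Q_n+F_n$ and $\widetilde Q_n+F_n$ equal $S_n+O(\log n)$.
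\end{proposition}

In the Hilbert--Schmidt class one would now let $n\to\infty$. In our
setting the terms diverge, so we estimate them at finite $n$, one length
scale at a time. We show that $\log_+|p_n|$ is accounted for by the thin
intervals, and that the zeros outside $[-2,2]$ are counted by the
capacities $\kappa_m(\pm Z_j)$.

Section 2 proves Proposition \ref{sumrule} and relates zeros to capacity.
Section 3 contains an energy estimate, which gives the upper bound on
$S_n$ in Section 4. In Section 5 we use the Weyl solution to show that
$p_n$ is large on thin intervals, and the lower bound follows in Section
6. In Section 7 the same tools give

\begin{proposition}\label{green}
For $0<s\le1$ there is $C$, depending only on $R$, $\kappa_*$ and $s$,
such that
$$\sum_{j\ge0}2^{-sj}\phi_{j,m}\le C\Bigl(\int g_m^s\,d\sigma
+\int_{|x|>2}(|x|-2)^{1+s/2}\,d\omega_m\Bigr).$$
If $[-2,2]$ is not $m$-thin, the two sides are comparable.
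\end{proposition}

Theorem \ref{main} and Corollary \ref{bilip} are deduced in Section 8.

\section{Zeros and capacity}
We write $x\lesssim y$ for $x\le Cy$, and $x\asymp y$ for
$x\lesssim y\lesssim x$. Constants may depend on $R$, $\kappa_*$ and $s$;
any other dependence is indicated. For the potential theory we use, see
\cite{SaffTotik}.

We recall some facts from \cite[Chapter III]{Szego}. Let $\lambda_i>0$ be
the Christoffel numbers, so that $\int P\,d\nu=\sum\lambda_iP(x_i)$ when
$\deg P\le2n-1$. The Chebyshev--Markov--Stieltjes inequalities give
\begin{equation}\label{cms}
\nu\bigl((x_{i-1},x_{i+1})\bigr)\ge\lambda_i,\qquad 1<i<n.
\end{equation}
Let $K(z)=\sum_{k<n}|p_k(z)|^2\ge1$. By the Christoffel--Darboux formula,
$$K(z)=a_n\frac{\im(p_n(z)\overline{p_{n-1}(z)})}{\im z},\qquad
\lambda_i^{-1}=K(x_i)=a_np_n'(x_i)p_{n-1}(x_i).$$
Since $|p_{n-1}|\le K^{1/2}$ and $a_n\le R$, we get
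\begin{equation}\label{cd}
|\im z|\le R|p_n(z)|,\qquad 1\le\lambda_i^{-1/2}\le R|p_n'(x_i)|.
\end{equation}

\begin{proof}[Proof of Proposition \ref{sumrule}]
For real $t$ we have $\int\log|x-t|\,d\sigma(x)=\frac14t^2-\frac12-F(t)$.
Also $p_n(x)=(a_1\cdots a_n)^{-1}\prod(x-x_i)$. The $x_i$ are the
eigenvalues of the upper left $n\times n$ corner of $J$, so
$\sum x_i^2=\sum_{k\le n}b_k^2+2\sum_{k<n}a_k^2$. Hence
$$\int\log|p_n|\,d\sigma+F_n=S_n-\tfrac12a_n^2.$$
Replacing $x$ by $x+in^{-2}$ increases $|p_n|$. It increases the integral
by at most $1/n$, because $\int_\R\log|1+i\eps/x|\,dx=\pi\eps$ and
$\sigma'\le1/\pi$. So by \eqref{cd},
$$\int\log|p_n|\,d\sigma\le Q_n\le\widetilde Q_n\le
\int\log|p_n|\,d\sigma+1+\log(Rn^2).\qedhere$$
\end{proof}

Only $O(2^m)$ of the $m$-cells meet the support of $\nu$, so
\begin{equation}\label{light}
\nu(\R\setminus E_m)\lesssim2^{-m}.
\end{equation}
Suppose $\kappa=\kappa_m(X)>0$. Then $1/\kappa$ is the minimum of
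\begin{equation}\label{energy}
\iint\log\frac{e|X|}{|x-x'|}\,d\eta(x)\,d\eta(x')
\end{equation}
over probability measures $\eta$ on $E_m\cap X$. The minimizer is the
equilibrium measure, and it obeys
\begin{equation}\label{potential}
V(z):=\int\log\frac{e|X|}{|z-x|}\,d\eta(x)=\frac1\kappa-g(z)\le\frac1\kappa,
\end{equation}
where $g$ is the Green's function of the complement of $E_m\cap X$.

The first lemma says that a few zeros cannot make a polynomial small on
all the heavy cells.

\begin{lemma}\label{few}
Let $m\ge4$, $|X|\ge2^{-m/2}$ and $\kappa=\kappa_m(X)>0$. Let
$z_1,\dots,z_d\in\C$, where $0\le d\le\kappa m/20$. Then there is a heavy
$m$-cell $\Delta$, whose interior meets $X$, such that
$$\prod_{i=1}^d\min\Bigl(1,\frac{|x-z_i|}{|X|}\Bigr)\ge e^{-m}
\qquad\text{for all }x\in\Delta.$$
\end{lemma}

\begin{proof}
Let $z\in\C$. Applying \eqref{potential} at the point of $X$ nearest to
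$z$ gives $\int\log_+(|X|/|x-z|)\,d\eta(x)\le1/\kappa$. The integrand is
at least $m/6$ when $|x-z|\le2^{1-m}$, so
\begin{equation}\label{smallmass}
\eta\{x:|x-z|\le2^{1-m}\}\le\frac6{\kappa m}.
\end{equation}
Thus the points within $2^{1-m}$ of some $z_i$ have $\eta$-measure at
most $3/10$. The points where $\sum_i\log_+(|X|/|x-z_i|)\ge m/2$ have
$\eta$-measure at most $1/10$. As $\eta$ has no atoms, some $x'\in X$
outside both sets is interior to a heavy cell $\Delta$. For $x\in\Delta$
we have $|x-z_i|\ge|x'-z_i|/2$, so the product is at least
$2^{-d}e^{-m/2}\ge e^{-m}$.
\end{proof}

The second lemma says that many zeros force large capacity, provided
$p_n$ is not too big.

\begin{lemma}\label{many}
Let $Z$ be a compact interval containing exactly $d$ zeros of $p_n$. Let
$H\ge1$, and suppose $R|p_n|\le|Z|e^H$ on the closed disc of radius
$4|Z|$ about the midpoint of $Z$. Then:
\begin{enumerate}
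\item $d\le H+1$.
\item If $Z$ is a union of $m$-cells, $|Z|\le R$, $H\le m/10$, and $m$ is
large enough in terms of $R$, then $d\lesssim1+m\kappa_m(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Relabel the zeros in $Z$ as $x_1<\dots<x_d$. On the boundary of the disc
we have $|z-x_l|\ge e|Z|$. The maximum principle for
$p_n/\prod_{l\le d}(z-x_l)$, together with \eqref{cd}, gives
$$1\le\lambda_i^{-1/2}\le R|p_n'(x_i)|\le
e^H\prod_{l\ne i}\frac{|x_i-x_l|}{e|Z|}.$$
Therefore
\begin{equation}\label{zeroenergy}
\lambda_i\ge e^{-2H},\qquad\sum_{l\ne i}\log\frac{e|Z|}{|x_i-x_l|}\le H.
\end{equation}
Each term of the sum is at least $1$, which proves (1).

For (2), we may assume $k=\lfloor d/3\rfloor\ge1$. By \eqref{cms} and
\eqref{zeroenergy}, each interval $(x_{3i-2},x_{3i})$, $1\le i\le k$, has
mass at least $e^{-m/5}$. By \eqref{light} it contains a point $y_i$ of a
heavy cell $\Delta_i$, and necessarily $\Delta_i\subseteq Z$. For $l>i$
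we have $y_l-y_i\ge x_{3l-2}-x_{3i}$, so
$$\sum_{l>i}\log\frac{e|Z|}{y_l-y_i}\le H.$$
Let $\eta$ be the average of the uniform probability measures on the
$\Delta_i$. The mean of $\log(e|Z|/|x-x'|)$ over $\Delta_i\times\Delta_l$
is $O(m)$ if $i=l$. If $i\ne l$ it is at most
$\log(e|Z|/|y_i-y_l|)+O(1)$, since $|y_i-y_l|\le|x-x'|+2^{1-m}$. Using
$\eta$ in \eqref{energy}, and recalling that $k\lesssim m$, we find
$$\frac1{\kappa_m(Z)}\lesssim\frac{km+kH+k^2}{k^2}\lesssim\frac mk.\qedhere$$
\end{proof}

We end with a convention. When working with $\Phi_N$ we write
$m_j=\lfloor2^{-j}N\rfloor$, and call $j\ge0$ \emph{admissible} if
$m_j\ge L\log N$. Here $L$ is a large constant to be chosen. Since
$\phi_{j,m}\le3$, the inadmissible $j$ contribute $O(L\log N)$ to
$\Phi_N$. For admissible $j$ and large $L$, the interval $Z_j$ is a union
of $m_j$-cells, and $N^{-2}$ and $2^{-m_j/2}$ are as small as we please
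relative to $4^{-j}$. Note that $Z_j$ and all members of $\X_j$ have
length $\gtrsim4^{-j}$.

\section{An energy estimate}
Write $z=2\cos\zeta$ with $\zeta=\theta+iy$. For $X\in\X_j$, let
$I\subseteq[0,\pi]$ be the corresponding interval, let $r=|I|=\pi2^{-j}$,
and let $\rho_X=\max_I\sin\theta$. Then
\begin{equation}\label{geometry}
r\lesssim\rho_X,\qquad|X|\asymp r\rho_X,\qquad\sigma(X)\asymp r\rho_X^2.
\end{equation}
Within distance $4r$ of $I$ we have $|\sin\zeta|\lesssim\rho_X$. So for
$\zeta,\zeta'$ in that region,
\begin{equation}\label{distortion}
\frac{|2\cos\zeta-2\cos\zeta'|}{|X|}\lesssim\frac{|\zeta-\zeta'|}{r}.
\end{equation}

In this section $U$ is either $n^{-1}\log|p_n|$ or a finite $g_m$, and
$u(\zeta)=U(2\cos\zeta)$. Thus $u$ is subharmonic, $2\pi$-periodic, and
even in both $\theta$ and $y$. Moreover $u_+$ is continuous, $u$ is
harmonic where it is positive, and $u-|y|$ is bounded above. Integrals in
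$\theta$ are over one period, and $\|u_+\|_1=\int u_+(\theta)\,d\theta$.
The function $u-|y|$ is majorized by the Poisson integral of $u_+$. With
the maximum principle, this gives
\begin{equation}\label{poisson}
\sup_{|y|\le t}u\le t+C(1+t^{-1})\|u_+\|_1,\qquad t>0.
\end{equation}
For $0<p\le1$ put
$$v=(u-2|y|)_+,\qquad f=v^{(1+p)/2},\qquad
\En_p(\theta,t)=\iint_{|\zeta-\theta|<t}|\nabla f|^2 .$$

The next result turns local bounds on $u$, which involve the unknown
energy $\En_p$, into a global bound which does not.\footnote{The tools are
classical: Caccioppoli's inequality and the Courant--Lebesgue lemma.
Testing a set for thinness scale by scale goes back to Wiener's criterion;
for subsets of a line, compare \cite{Benedicks}.}

\begin{proposition}\label{global}
For each $0<s\le1$ there is $\eps>0$ with the following property. Let
$\B_j\subseteq\X_j$ with $\B_0=\emptyset$, let $0<\delta\le1/2$, and let
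$K\ge1$. Suppose that whenever $2^{-j}\ge\delta$,
$X\in\X_j\setminus\B_j$ and $\theta\in I$,
\begin{equation}\label{local}
r\,u_+(\theta)^p\le Kr^{1+p}+\eps\,\En_p(\theta,4r)
\qquad\text{for }p\in\{s,1\}.
\end{equation}
Put $W_p=\delta^p+\sum_j2^{-pj}\sum_{X\in\B_j}\sigma(X)$. Then
$$\int U_+^s\,d\sigma\lesssim_KW_s,\qquad\|u_+\|_1^2\lesssim_KW_1.$$
\end{proposition}

We need two lemmas. The first is used to prove the proposition, and the
second to verify \eqref{local}. Their proofs are given at the end of the
section. In both, the constants depend only on $p$.

\begin{lemma}\label{cacc}
Let $w=1$, or let $w=\sin^2\theta+b^2$ with $b>0$ and $b^2\ge\|u_+\|_1$.
Then $f\in H^1_{\rm loc}$ and
$$\iint w\,|\nabla f|^2\,d\theta\,dy\lesssim\int w\,u_+^p\,d\theta .$$
\end{lemma}

\begin{lemma}\label{circle}
For $\theta\in\R$ and $r>0$ there is a circle $\Gamma$ about $\theta$,
with radius in $(2r,4r)$, such that $h=\min_\Gamma v$ obeys
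$$u_+(\theta)^{1+p}\lesssim r^{1+p}+h^{1+p}+\En_p(\theta,4r).$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{global}]
Define
$$\ell(\theta)=\max\Bigl(2\pi\delta,\ \sup_I\bigl(2|I|-
\tfrac18\dist(\theta,\pm I+2\pi\mathbb Z)\bigr)\Bigr),$$
where $I$ runs over the intervals corresponding to $\bigcup_j\B_j$. Then
$\ell\le\pi$, and $\ell$ is Lipschitz with constant $1/8$. By
\eqref{geometry},
\begin{equation}\label{ellW}
\int\ell^p\sin^2\theta\,d\theta\lesssim W_p .
\end{equation}

Given $\theta\in[0,\pi]$, choose $j$ with
$\ell(\theta)/2<r\le\ell(\theta)$, and choose $X\in\X_j$ with
$\theta\in I$. Then $2^{-j}>\delta$. Also $X\notin\B_j$, since otherwise
$\ell(\theta)\ge2r$. So \eqref{local} and symmetry give
\begin{equation}\label{local2}
u_+(\theta)^p\le K\ell(\theta)^p+
2\eps\,\frac{\En_p(\theta,4\ell(\theta))}{\ell(\theta)}
\qquad\text{for all }\theta.
\end{equation}

Let $w$ be as in Lemma \ref{cacc}, with $b\ge\max\ell$ in the second
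case. If $|\theta'-\theta|<4\ell(\theta)$, then
$\ell(\theta')\asymp\ell(\theta)$ and $w(\theta')\asymp w(\theta)$, with
absolute constants. By Fubini's theorem and Lemma \ref{cacc},
$$\int w\,\frac{\En_p(\theta,4\ell(\theta))}{\ell(\theta)}\,d\theta
\lesssim\iint w\,|\nabla f|^2\lesssim\int w\,u_+^p .$$
If $\eps$ is small, we may therefore integrate \eqref{local2} and absorb
the last term:
\begin{equation}\label{absorbed}
\int w\,u_+^p\le2K\int w\,\ell^p .
\end{equation}

Put $\beta^2=\int\ell$. The Lipschitz bound gives $\max\ell\le\beta$.
Taking $w=1$ and $p=1$ gives $\|u_+\|_1\le2K\beta^2$. So
\eqref{absorbed} also holds with $w=\sin^2\theta+2K\beta^2$. In view of
\eqref{ellW}, both conclusions will follow from
\begin{equation}\label{edge}
\beta^2\int\ell^p\lesssim\int\ell^p\sin^2\theta .
\end{equation}
The set where $|\sin\theta|<\beta/20$ has measure less than $\beta/2$. So
it contributes at most $\beta^2/2$ to $\int\ell$, and at most
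$\beta^{1+p}/2$ to $\int\ell^p$. Since $\ell^p\ge\beta^{p-1}\ell$, its
complement contributes at least $\beta^{1+p}/2$ to $\int\ell^p$, which is
thus at least half of that integral. This proves \eqref{edge}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cacc}]
The function $v$ is continuous and vanishes for large $|y|$. On the open
set $\{v>0\}$, its Laplacian is $-4$ times length measure on $\{y=0\}$.
Let $\chi(\theta)$ be smooth and periodic, and test against
$\chi^2(v^p-t)_+$ with $t>0$. This gives
$$p\iint_{v^p>t}\chi^2v^{p-1}|\nabla v|^2\le4\int\chi^2u_+^p
+2\iint_{v^p>t}|\chi\chi'|\,v^p|\nabla v| .$$
Apply Cauchy--Schwarz and let $t\to0$ to get
\begin{equation}\label{cacc2}
\iint\chi^2|\nabla f|^2\lesssim\int\chi^2u_+^p+\iint(\chi')^2f^2 .
\end{equation}
The choice $\chi=1$ shows that $f\in H^1_{\rm loc}$ and settles the case
$w=1$. It also settles the case $b>1$, where $w\asymp b^2$.

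If $b\le1$, take $\chi=\sqrt w$, so that $|\chi'|\le1$. By
\eqref{poisson}, $f$ vanishes for $|y|\ge Cb$. Poincar\'e's inequality in
$y$ and the case $w=1$ then give
$$\iint f^2\lesssim b^2\iint|\nabla f|^2\lesssim b^2\int u_+^p
\le\int w\,u_+^p .$$
Now insert this in \eqref{cacc2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{circle}]
By Cauchy--Schwarz,
$$\int_{2r}^{4r}\Bigl(\int_{|\zeta-\theta|=t}|\nabla f|\Bigr)^2\frac{dt}t
\le2\pi\,\En_p(\theta,4r).$$
So on some such circle $\Gamma$, the oscillation of $f$ is
$\lesssim\En_p(\theta,4r)^{1/2}$. The claim follows because
$u(\theta)\le\max_\Gamma u\le\max_\Gamma v+8r$.
\end{proof}

\section{Proof of Theorem \ref{twosided} (the upper bound)}
Let $N=An$, $m_j=\lfloor2^{-j}N\rfloor$ and $U=n^{-1}\log|p_n|$. We first
check \eqref{local}.

\begin{lemma}\label{polylocal}
Let $L$ be large, let $j$ be admissible, and suppose $X\in\X_j$ is not
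$m_j$-thin. Then for $\theta\in I$,
$$r\,u_+(\theta)\lesssim Ar^2+A^{-1}\En_1(\theta,4r),$$
with a constant independent of $A$ and $L$.
\end{lemma}

\begin{proof}
Write $m=m_j\asymp Anr$ and $\En=\En_1(\theta,4r)$. Take $\Gamma$ and $h$
from Lemma \ref{circle} with $p=1$. Since $r\En^{1/2}\le Ar^2+\En/A$, it
suffices to prove $rh\lesssim Ar^2+\En/A$. We may assume $h>16r$.

The function $P(\zeta)=p_n(2\cos\zeta)$ obeys $|P|\ge e^{nh}$ on
$\Gamma$. Let $\zeta_1,\dots,\zeta_d$ be its zeros inside $\Gamma$, with
multiplicity.

\underline{Case 1}: $d\le\kappa_*m/20$. By the minimum modulus principle,
$$|P(\zeta)|\ge e^{nh}\prod_i\frac{|\zeta-\zeta_i|}{8r}
\qquad\text{inside }\Gamma.$$
Apply Lemma \ref{few} with $z_i=2\cos\zeta_i$. The resulting heavy cell
$\Delta$ lies in $[-2,2]$. Its preimage in $[0,\pi]$ meets $I$ and has
length $O(2^{-m/2})\le r$, so it lies inside $\Gamma$. By
\eqref{distortion}, we have $|p_n|\ge e^{nh-Cm}$ on $\Delta$. But
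$\int_\Delta p_n^2\,d\nu\le1$ and $\nu(\Delta)\ge4^{-m}$. Hence
$nh\lesssim m$, that is, $h\lesssim Ar$.

\underline{Case 2}: $d>\kappa_*m/20$. By Rouch\'e's theorem, $P$ takes
each value of modulus less than $e^{nh}$ exactly $d$ times inside
$\Gamma$. Let $\Omega$ be the set of points inside $\Gamma$ where
$h/2<u<h$. Changing variables,
$$\iint_\Omega|\nabla u|^2=\frac1{n^2}\iint_\Omega\Bigl|\frac{P'}P\Bigr|^2
=\frac{\pi dh}n\gtrsim Arh .$$
On $\Omega$ we have $u>8r>2|y|$, so $|\nabla u|\le|\nabla v|+2$. Thus
$Arh\lesssim\En+r^2$.
\end{proof}

Put $\delta=2L(\log N)/N$, so that $2^{-j}\ge\delta$ implies that $j$ is
admissible. We may assume $\delta\le1/2$, since bounded values of $n$
only affect the constant in the theorem. We may also assume that $[-2,2]$
is not $N$-thin, since otherwise $\Phi_N\ge N\ge n$.

For $2^j\le N$ let $\B_j$ consist of the $m_j$-thin members of $\X_j$,
and let $\B_j=\emptyset$ otherwise. If $A$ is large, Lemma
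\ref{polylocal} lets us apply Proposition \ref{global} with $s=1$.
Setting $b^2=\|u_+\|_1+\delta^2$, we obtain
\begin{equation}\label{Qbound}
Q_n+nb^4\lesssim_{A,L}\Phi_N+\log N .
\end{equation}
As $\Phi_N\lesssim N$, this also shows that $b\lesssim_{A,L}1$.

It remains to bound $F_n$. We treat the zeros above $2$; those below $-2$
are handled symmetrically. Note that $|z-2|=4|\sin(\zeta/2)|^2\ge y^2$.

Suppose $2^{-j}\ge b$. On the disc associated with $Z_j$ in Lemma
\ref{many} we have $|y|\lesssim2^{-j}$, and so $u\lesssim2^{-j}$ by
\eqref{poisson}. That lemma therefore applies with
$$H\lesssim n2^{-j}+\log N\lesssim(A^{-1}+L^{-1})\,m_j ,$$
where the constants do not depend on $A$ or $L$. Now fix $A$ and $L$ so
large that $H\le m_j/10$. Then $Z_j$ contains
$\lesssim1+m_j\kappa_{m_j}(Z_j)$ zeros, and $F\lesssim8^{-j}$ at each of
them. In total these zeros contribute $\lesssim1+\Phi_N$ to $F_n$.

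The remaining zeros above $2$ lie in an interval $Z=[2,2+Cb^2]$. For this
interval, \eqref{poisson} allows $H\lesssim nb+\log N$. By Lemma
\ref{many}(1), they contribute $\lesssim b^3(nb+\log N)$ to $F_n$. With
\eqref{Qbound} and Proposition \ref{sumrule}, we conclude that
$S_n\lesssim\Phi_{An}+\log n$. Any sufficiently large $A$ will do.

\section{Some Weyl theory}
In this section and the next we work with $\Phi_n$, so that
$m_j=\lfloor2^{-j}n\rfloor$. The constants in this section do not depend
on $\kappa_*$ or $L$.

For $X\in\X_j$, let $D$ be the closed disc of radius $|X|/4$ about the
midpoint of $X$. Its \emph{top arc} is the part of $\partial D$ where
$\im z\ge|X|/8$. Let $X'$ be the concentric interval of length $|X|/8$.
By ``half of $X'$'' we mean a subset of Lebesgue measure at least
$|X'|/2$. Such a subset has $\sigma$-measure $\gtrsim\sigma(X)$.

Let $G(2\cos\zeta)=|y|$ be the Green's function of the complement of
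$[-2,2]$. On $D$ we have
$$4(\sin^2\theta+\sinh^2y)=|z^2-4|\asymp\rho_X^2,\qquad
|\im z|=2|\sin\theta\,\sinh y| .$$
Also $|\sin\theta|\ge\tanh|y|$ there, because $|\re z|\le2$. It follows
that
\begin{equation}\label{onD}
|\sin\theta|\asymp\rho_X\ \text{ on }D,\qquad
G\asymp2^{-j}\ \text{ on the top arc}.
\end{equation}

Define $\alpha\ge0$ by $n\alpha^2=\sum_iG(x_i)$. Hundertmark and Simon
\cite{HS} proved that the eigenvalues of a Jacobi matrix outside $[-2,2]$
obey $\sum\sqrt{E^2-4}\le\sum|b_k|+4\sum|a_k-1|$. Apply this to the
$n\times n$ corner of $J$, continued by the free parameters. By the
min-max principle and Cauchy--Schwarz, we get
$\sum_iG(x_i)\lesssim\sqrt{nS_n}$. That is,
\begin{equation}\label{alpha}
n\alpha^4\lesssim S_n .
\end{equation}

Our goal is the following.

\begin{proposition}\label{large}
Let $\kappa_*$ be small, and let $\Lambda$ and $L$ be large. Suppose $j$
is admissible, $X\in\X_j$ is $m_j$-thin, and $\rho_X\ge\Lambda\alpha$.
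Then
$$\log|p_n(x+in^{-2})|\gtrsim m_j\qquad\text{for $x$ in half of $X'$}.$$
\end{proposition}

We first show that $p_n$ is large away from the real axis.

\begin{lemma}\label{toparc}
Let $\Lambda$ and $L$ be large. If $j$ is admissible, $X\in\X_j$ and
$\rho_X\ge\Lambda\alpha$, then $\log|p_n|\gtrsim m_j$ on the top arc.
\end{lemma}

\begin{proof}
Write $z=w+w^{-1}$ with $|w|=e^{-G(z)}$, and consider the polynomial
$q(w)=w^np_n(w+w^{-1})$. Its zeros in the open unit disc are the real
points $w_i$ corresponding to the $x_i$ outside $[-2,2]$.

By \eqref{cd}, $|q(e^{-1/n+it})|\gtrsim|\sin t|/n$. For $z$ on the top arc
we have $G(z)\ge2/n$. In the disc of radius $e^{-1/n}$, the Poisson
integral of $\log|2\sin t|$ at $w$ is therefore
$\log|1-e^{2/n}w^2|\ge-C\log n$. Apply the Poisson--Jensen formula in this
disc, whose Green's function is smaller than that of the unit disc:
$$\log|q(w)|\ge-C\log n-\sum_i\log\Bigl|\frac{1-w_iw}{w-w_i}\Bigr| .$$
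The $i$-th term of the sum equals
$$\frac12\log\Bigl(1+\frac{(1-|w|^2)(1-w_i^2)}{|w-w_i|^2}\Bigr)
\le\frac{2G(z)G(x_i)}{(\im w)^2}.$$
By \eqref{onD}, $|\im w|\gtrsim\rho_X$. So for large $\Lambda$ the sum is
at most $nG(z)/2$. Hence $\log|p_n(z)|\ge nG(z)/2-C\log n$, and
\eqref{onD} and admissibility finish the proof.
\end{proof}

To carry this information down to the axis we use a barrier.

\begin{lemma}\label{barrier}
Let $X\in\X_j$ be $m$-thin, with $\kappa_*\le1/4$. There is a continuous
function $\Psi\ge0$ on $D$, harmonic off $E_m$, such that:
\begin{enumerate}
\item $\Psi\ge1$ on $D\cap E_m$. If $2^{-m}\le|X|/8$, then $\Psi\ge1$ at
all points of $D$ within $2^{-m}$ of $E_m$.
\item For each $0\le t\le|X|/16$, we have $\Psi(x+it)\lesssim\kappa_*$
for $x$ in half of $X'$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\kappa=\kappa_m(X)=0$, then $E_m$ misses the interior of $X$, and we
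take $\Psi=0$. Otherwise take $\Psi=2\kappa V=2-2\kappa g$, with $V$ and
$g$ as in \eqref{potential}. The first claim in (1) is clear. In the
second, the point is within $2^{-m}$ of a heavy cell contained in $X$.
Comparison with the Green's function of that one cell gives $g\le2$
there. Finally, the mean of $V(x+it)$ over $X'$ is $O(1)$, which gives
(2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
Write $m=m_j$, and consider the Weyl solution
$$\psi(z)=\int\frac{p_n(x)}{x-z}\,d\nu(x).$$
By orthogonality, $p_n(z)\psi(z)=\int(x-z)^{-1}p_n(x)^2\,d\nu(x)$. Hence
\begin{equation}\label{product}
|\im z|\lesssim|p_n(z)\psi(z)|\le|\im z|^{-1}
\qquad\text{on }D\setminus\R.
\end{equation}
Let $\psi_1$ be the part of the integral defining $\psi$ that is taken
over $X\setminus E_m$, and let $\psi_2=\psi-\psi_1$. By Cauchy--Schwarz
and \eqref{light},
\begin{equation}\label{pieces}
|\psi_1(z)|\lesssim\frac{2^{-m/2}}{|\im z|},\qquad
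|\psi_2(z)|\le\frac1{\dist(z,E_m\cup(\R\setminus X))}.
\end{equation}
On the top arc $\im z\ge n^{-2}$. So Lemma \ref{toparc}, \eqref{product}
and \eqref{pieces} give $\log|\psi_2|\le-cm$ there, for some $0<c<1$.

Let $h$ be the Poisson integral in $D$ of the function that equals $-cm$
on the top arc and $\log_+(1/|\im z|)$ on the rest of $\partial D$. Then
$h\ge-m$. On the concentric disc of half the radius,
$h\le-c'm+C\log n$ for some $c'>0$.

Let $\Omega$ be the set of interior points of $D$ at distance more than
$2^{-m}$ from $E_m$. By \eqref{pieces}, $\psi_2$ is analytic near
$\overline\Omega$, and $\log|\psi_2|\le m$ on $\overline\Omega$. We claim
that
$$\log|\psi_2|\le h+2m\Psi\qquad\text{in }\Omega .$$
The difference of the two sides is subharmonic and bounded above. The
inequality holds on $\partial\Omega\cap\partial D$, apart from at most
four points, by the choice of $h$. It holds on the rest of
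$\partial\Omega$ because $\Psi\ge1$ there. So the claim follows from the
maximum principle.

By Lemma \ref{barrier}, for $x$ in half of $X'$ the point $z=x+in^{-2}$
has $\Psi(z)\le C\kappa_*<1$, and so lies in $\Omega$. For small
$\kappa_*$ and large $L$ we get $\log|\psi_2(z)|\le-c'm/2$. With
\eqref{pieces}, this gives $\log|\psi(z)|\le-c''m$ for some $c''>0$. The
lower bound in \eqref{product} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{twosided} (the lower bound)}
We need only consider admissible $j$, and we begin with the thin
intervals. Those with $\rho_X<\Lambda\alpha$ occur only when
$2^{-j}\lesssim\alpha$, and for each $j$ their total $\sigma$-measure is
$\lesssim\alpha^3$. By \eqref{alpha}, they contribute
$\lesssim n\alpha^4\lesssim S_n$ to $\Phi_n$.

To each remaining thin interval $X\in\X_j$, Proposition \ref{large}
assigns a subset of $\sigma$-measure $\gtrsim\sigma(X)$ on which
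$m_j\lesssim\log_+|p_n(x+in^{-2})|$. The $m_j$ decrease geometrically. So
for fixed $x$, the sum of those $m_j$ that obey this inequality is also
$\lesssim\log_+|p_n(x+in^{-2})|$. Integrating against $\sigma$ and using
Proposition \ref{sumrule}, we obtain
\begin{equation}\label{inside}
\sum_{j\text{ admissible}}m_j\,\sigma(T_{j,m_j})
\lesssim S_n+\widetilde Q_n\lesssim S_n+\log n .
\end{equation}

For the other terms of $\Phi_n$, put $\xi_j=2+\frac124^{-j}$.

\begin{lemma}\label{outliers}
Let $A$ and $L$ be large, and let $j$ be admissible. For either sign,
$p_{An}$ has at least $m_j\kappa_{m_j}(\pm Z_j)/20$ zeros in
$\{|x|>\xi_j\}$.
\end{lemma}

\begin{proof}
By symmetry we may take the plus sign. Write $m$, $Z$, $\xi$ for $m_j$,
$Z_j$, $\xi_j$. Let $z_1,\dots,z_d$ be the zeros in question, and suppose
that $d<m\kappa_m(Z)/20$. Put
$$q(x)=\prod_{i=1}^d\frac{x-z_i}{\max(|Z|,\dist(z_i,Z))}.$$
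By Lemma \ref{few}, $|q|\ge e^{-m}$ on some heavy cell
$\Delta\subseteq Z$. On $[-\xi,\xi]$, each factor of $q$ has modulus
$\lesssim1+4^j(\xi-x)$.

Let $M=B2^j$ with $B\in\N$, and let $k$ be the Fej\'er polynomial of
degree $M-1$ given by
$$k(\xi\cos\theta)=\Bigl(\frac{\sin(M\theta/2)}{M\sin(\theta/2)}\Bigr)^2 .$$
On $[-\xi,\xi]$ we have $0\le k\le\min\bigl(1,2\xi M^{-2}/(\xi-x)\bigr)$.
Since $d\le m$, the polynomial $P=qk^m$ obeys $|P|\le C^m$ there, with
$C$ independent of $B$.

On $Z$ we have $x=\xi\cosh y$ with $y\asymp2^{-j}$. So $\min_Zk\to\infty$
as $B\to\infty$, uniformly in $j$. Also $x^2-\xi^2\ge4^{-j}\ge2^{-m}$ on
$Z$. Hence, for a large fixed $B$,
$$\int(x^2-\xi^2)P^2\,d\nu\ge
8^{-m}e^{-2m}\bigl(\min_Zk\bigr)^{2m}-\xi^2C^{2m}>0 .$$
Now $\deg P\le mM\le Bn$. If $A>B$, Gauss quadrature at the zeros of
$p_{An}$ computes this integral exactly. But $P$ vanishes at every node
with $|x|>\xi$, so the quadrature sum is at most $0$. This is a
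contradiction.
\end{proof}

Since $F(x)\gtrsim\sum_{j:\,\xi_j<|x|}8^{-j}$, Lemma \ref{outliers} and
Proposition \ref{sumrule} give
$$\sum_{j\text{ admissible}}8^{-j}m_j
\bigl(\kappa_{m_j}(Z_j)+\kappa_{m_j}(-Z_j)\bigr)
\lesssim F_{An}\lesssim S_{An}+\log n .$$
Adding \eqref{inside} gives $\Phi_n\lesssim S_{An}+\log n$. This
completes the proof of Theorem \ref{twosided}.

\section{The Green's function result}
We prove Proposition \ref{green} by treating its two integrals
separately.

\begin{lemma}\label{greenin}
We have $\sum_j2^{-sj}\sigma(T_{j,m})\lesssim\int g_m^s\,d\sigma$. The
reverse inequality holds if $[-2,2]$ is not $m$-thin.
\end{lemma}

\begin{proof}
We may assume that $g_m$ is finite. Let $X\in\X_j$ be $m$-thin, let
$\Psi$ be as in Lemma \ref{barrier}, and let $\chi$ be the harmonic
measure of the top arc in $D$. By \eqref{onD}, $g_m\ge G\ge c2^{-j}$ on
the top arc. The maximum principle in $D\setminus E_m$ gives
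$$g_m\ge c2^{-j}(\chi-\Psi)\qquad\text{on }D.$$
As $\kappa_*$ is small, $g_m\gtrsim2^{-j}$ on half of $X'$. Summing a
geometric series at each point, as for \eqref{inside}, proves the first
claim.

For the second, let $X\in\X_j$ not be $m$-thin, let $\theta\in I$, and
let $p\in\{s,1\}$. Take $\Gamma$ and $h$ from Lemma \ref{circle} with
$U=g_m$. Lift the equilibrium measure of $E_m\cap X$ to a measure $\eta$
on $I$. By \eqref{distortion}, the Green energy of $\eta$ in the disc
bounded by $\Gamma$ is at most
$$\iint\log\frac{8r}{|\theta'-\theta''|}\,d\eta(\theta')\,d\eta(\theta'')
\le\frac1{\kappa_*}+C .$$
So the support of $\eta$ has condenser capacity $\gtrsim1$ in this disc.
The function $f$ vanishes on that support and is at least $h^{(1+p)/2}$
on $\Gamma$. Dirichlet's principle gives
$h^{1+p}\lesssim\En_p(\theta,4r)$, and hence
$$u(\theta)^{1+p}\lesssim r^{1+p}+\En_p(\theta,4r).$$
By Young's inequality, $ru^p\le tu^{1+p}+C_tr^{1+p}$ for any $t>0$, so
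\eqref{local} follows. Apply Proposition \ref{global}, with $\B_j$ the
family of $m$-thin members of $\X_j$, and let $\delta\to0$.
\end{proof}

\begin{lemma}\label{greenout}
We have
$$\int_{|x|>2}(|x|-2)^{1+s/2}\,d\omega_m\asymp
\sum_j2^{-(3+s)j}\bigl(\kappa_m(Z_j)+\kappa_m(-Z_j)\bigr).$$
\end{lemma}

\begin{proof}
Let $\xi$ be $2$ or $\xi_j$, and let $\mathcal G$ be the Green's function
of the complement of $[-\xi,\xi]$ in the sphere. Points of $Z_j$ have the
form $x=\xi\cosh y$ with $y\asymp2^{-j}$. For two such points,
$$\mathcal G(x,\infty)=y\asymp2^{-j},\qquad
\mathcal G(x,x')=\log\frac{\sinh\frac12(y+y')}{\sinh\frac12|y-y'|}
\asymp\log\frac{e|Z_j|}{|x-x'|}.$$
Thus $Y=E_m\cap Z_j$ has Green capacity $\asymp\kappa_m(Z_j)$. Let
$\mu(\xi)$ be the harmonic measure of $Y$, seen from infinity, in the
complement of $[-\xi,\xi]\cup Y$. This is the Green equilibrium potential
of $Y$ at infinity, so $\mu(\xi)\asymp2^{-j}\kappa_m(Z_j)$.

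The measure $\omega_m$ is harmonic measure from infinity. So the maximum
principle gives
$$\omega_m(Z_j)\le\mu(2),\qquad\omega_m(\{|x|>\xi_j\})\ge\mu(\xi_j).$$
The corresponding bounds hold for $-Z_j$. Multiply by $2^{-(2+s)j}$ and
sum over $j$.
\end{proof}

Adding the two lemmas proves Proposition \ref{green}.

\section{Proof of Theorem \ref{main} and Corollary \ref{bilip}}

\begin{proof}[Proof of Theorem \ref{main}]
Interchanging sums shows that (1) is equivalent to
$\sum n^{-1-s}S_n<\infty$. This in turn is equivalent to
$\sum n^{-1-s}\min(S_n,n)<\infty$. Indeed, if $S_k\ge k$, then the terms
$k\le n\le2k$ contribute $\gtrsim k^{1-s}\ge1$ to the last series. If
that series converges, this can happen only finitely often.

By Theorem \ref{twosided}, (1) is therefore equivalent to
$\sum n^{-1-s}\Phi_n<\infty$. For given $j\ge0$ and $m\ge1$, there are
$2^j$ integers $n$ with $\lfloor2^{-j}n\rfloor=m$, and each is
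$\asymp2^jm$. So (1) holds if and only if
\begin{equation}\label{wiener}
\sum_{m\ge1}m^{-s}\sum_{j\ge0}2^{-sj}\phi_{j,m}<\infty .
\end{equation}
Each inner sum is finite, so Proposition \ref{green} shows that (2)
implies \eqref{wiener}.

Conversely, assume (1). Then $S_n=o(n)$, and Theorem \ref{twosided} gives
$\Phi_m=o(m)$. If $[-2,2]$ is $m$-thin then $\Phi_m\ge m$, so this fails
for all large $m$. Now \eqref{wiener} and the second half of Proposition
\ref{green} give (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{bilip}]
We use the same $R$ for both matrices, and constants may now depend on
the data of the corollary. By symmetry, it suffices to deduce
\eqref{wiener} for $\widetilde J$ from \eqref{wiener} for $J$. We may use
a smaller threshold $\kappa_*$ for $\widetilde J$. We may also ignore
bounded $m$ and all terms with $j\ge m/20$, since these have a finite
sum.

Let $m$ be large and let $\tilde m\in\{2m,2m+1\}$. Let $Y$ be an interval
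with $2^{-m/2}\le|Y|\lesssim1$. Let $\widetilde Y$ be an interval of
comparable length that contains the $C2^{-m}$-neighborhood of
$\Theta(Y)$, where $C$ is large. We claim that
\begin{equation}\label{transfer}
\tilde\kappa_{\tilde m}(\widetilde Y)\gtrsim\kappa_m(Y).
\end{equation}
The image of a heavy $m$-cell $\Delta$ has $\tilde\nu$-mass
$\gtrsim4^{-m}$, and it meets $O(2^m)$ of the $\tilde m$-cells. So one of
these, say $\widetilde\Delta$, is heavy for $\tilde\nu$. Assume
$\kappa_m(Y)>0$, let $\eta$ be the equilibrium measure of $E_m\cap Y$,
and spread each mass $\eta(\Delta)$ uniformly over $\widetilde\Delta$.

For pairs of cells more than $C2^{-m}$ apart, the kernel in
\eqref{energy} changes by $O(1)$. For the other pairs, the new kernel has
mean $O(m)$. By \eqref{smallmass}, the total $\eta\times\eta$-mass of
those pairs is $\lesssim1/(m\kappa_m(Y))$. So the new energy is
$\lesssim1/\kappa_m(Y)$, which proves \eqref{transfer}.

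The map $\Theta$ preserves distances to $\pm2$ up to constants. By
\eqref{geometry}, there is a fixed $j_0$ with the following property. For
each $\widetilde X\in\X_j$ there is $X\in\X_{j+j_0}$, of comparable
length and $\sigma$-measure, with $\Theta(X)$ in the middle half of
$\widetilde X$. If the threshold for $\widetilde J$ is small enough,
\eqref{transfer} gives
$$\sigma(\widetilde T_{j,\tilde m})\lesssim\sigma(T_{j+j_0,m}).$$

Next, apply \eqref{transfer} to $\Theta^{-1}$. This gives
$\tilde\kappa_m(Z_j)\lesssim\kappa_{2m}(Y')$ for an interval
$Y'\subset(2,\infty)$ whose length and distance from $2$ are
$\asymp4^{-j}$. The set $E_{2m}\cap Y'$ is covered by the $Z_i$ with
$|i-j|\le C$. If its capacity is positive, one of these intervals carries
a fixed fraction of its equilibrium measure. Hence
$$\tilde\kappa_m(Z_j)\lesssim\sum_{|i-j|\le C}\kappa_{2m}(Z_i),$$
and likewise for $-Z_j$. Summing the last two displays against
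$m^{-s}2^{-sj}$ gives \eqref{wiener} for $\widetilde J$.
\end{proof}

\end{document}
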